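\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theo}{Theorem}[section]
\newtheorem{mainthm}[theo]{Main Theorem}
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{cor}[theo]{Corollary}
\theoremstyle{definition}
\newtheorem{defin}[theo]{Definition}
\numberwithin{equation}{section}

\def\C{\mathbb C}
\def\Chat{\hat{\mathbb C}}
\def\D{\mathbb D}
\def\cA{\mathcal A}
\def\cC{\mathcal C}
\def\cE{\mathcal E}
\def\cK{\mathcal K}
\def\cN{\mathcal N}
\def\cP{\mathcal P}
\def\sm{\setminus}
\def\id{\mathrm{id}}
\DeclareMathOperator{\area}{area}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\subjclass[2020]{37F10, 37F31, 30D05}
\keywords{Newton's method, parabolic surgery, David homeomorphism, Goldberg--Milnor conjecture}

\begin{document}
\title[Parabolic surgery for all rational Newton maps]{Parabolic surgery for all rational Newton maps}
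\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that parabolic surgery is a canonical bijection between marked Newton maps of polynomials and Newton maps of functions $pe^q$, once both are normalized inside the basins where the surgery takes place. Nothing is assumed about the other critical orbits. This removes postcritical finiteness from a theorem of Mamayusupov. In particular, every rational Newton map is conjugate on its Julia set to the Newton map of a polynomial. The method also proves the Goldberg--Milnor conjecture on perturbations of parabolic cycles for all polynomials without irrationally indifferent cycles.
\end{abstract}
\maketitle

\section{Introduction}

Newton's method for an entire function $\Phi$ iterates $N_\Phi(z)=z-\Phi(z)/\Phi'(z)$. This map is rational precisely when $\Phi=pe^q$ with polynomials $p$ and $q$. Its finite fixed points are the roots of $p$, and they attract. The fixed point $\infty$ repels if $q$ is constant. If $n=\deg q\ge1$, it is parabolic with $n$ invariant immediate basins.

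An \emph{$n$-marking} of the Newton map $N_p$ of a polynomial is a choice of $n$ distinct roots, together with an invariant access to $\infty$ in the immediate basin of each.

\begin{defin}[Minimal Newton map]\label{Def:Min}
A marked map $N_p$ is \emph{minimal} if the critical orbits in the basins of the marked roots are finite. A map $N_{pe^q}$ with $\deg q\ge1$ is \emph{minimal} if each immediate basin of $\infty$ contains exactly one critical point, and every other critical orbit in the basin of $\infty$ first enters an immediate basin at that point.
\end{defin}

This is only a normalization inside the basins that the surgery changes. The remaining critical points may be recurrent and may accumulate at $\infty$. The map may be infinitely renormalizable or have indifferent cycles, and its Julia set may have positive area.

\begin{defin}[Surgery map]\label{Def:Surgery}
Let $f=N_p$ be marked, let $\cA$ be the union of the basins of the marked roots, and let $g=N_{\tilde pe^{q}}$. A \emph{surgery map} from $f$ to $g$ is a David homeomorphism $\psi$ of $\Chat$ fixing $\infty$ such that:
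\begin{enumerate}[(a)]
\item $\psi(\cA)$ is the basin of $\infty$ for $g$, and $\psi\circ f=g\circ\psi$ outside $\cA$;
\item $\bar\partial\psi=0$ almost everywhere outside $\cA$;
\item $\psi$ also conjugates $f$ to $g$ on the prime ends of the components of $\cA$, and takes the marked accesses to the dynamical accesses.
\end{enumerate}
\end{defin}

\begin{mainthm}\label{Thm:Main}
Let $d\ge3$ and $1\le n\le d$.
\begin{enumerate}[(a)]
\item Every $n$-marked Newton map of a polynomial, of degree $d$, admits a surgery map to a minimal Newton map $N_{pe^q}$ with $\deg q=n$. The latter is unique up to affine conjugacy.
\item Every Newton map $N_{pe^q}$ of degree $d$ with $\deg q=n$ receives a surgery map from a minimal $n$-marked Newton map of a polynomial. The latter is unique up to affine conjugacy respecting the marking.
\end{enumerate}
Hence parabolic surgery is a canonical bijection between the affine classes of minimal maps of the two kinds. It preserves the dynamics and the embedding of the Julia sets.
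\end{mainthm}

Accesses and David homeomorphisms are recalled in Sections~\ref{Sec:Newton} and~\ref{Sec:Tools}. Mamayusupov \cite{Ma1,Ma2} obtained this bijection for postcritically finite Newton maps of polynomials. Their counterparts, the postcritically minimal maps, are the minimal maps $N_{pe^q}$ all of whose critical orbits outside the basin of $\infty$ are finite. Each of his two tools restricts the critical orbits. Ha\"issinsky's parabolic surgery \cite{Ha1} needs the repelling point not to be accumulated by recurrent critical orbits (see \cite[\S3]{Ma1}). The plumbing surgery of Cui and Tan \cite{CT}, which goes the opposite way, needs the map to be geometrically finite. We remove both restrictions.

Goldberg and Milnor \cite{GM} conjectured that the immediate basin of any parabolic cycle of a polynomial can be made attracting by a small perturbation that does not change the topological dynamics on the Julia set. This is known for geometrically finite maps \cite{Ha2,Ka,CT}. Gao, Gao and Peng \cite{GGP1,GGP2} recently proved the analogous statement for rational maps with a Cantor Julia set and for simple parabolic maps. Our proof of part (b) gives the following.

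\begin{theo}[Goldberg--Milnor perturbations]\label{Thm:GM}
Let $g$ be a rational map with a parabolic cycle $\beta$. Assume that either
\begin{enumerate}[(i)]
\item $g=N_{pe^q}$ and $\beta=\infty$, or
\item $g$ is a polynomial with no irrationally indifferent cycle whose period divides the period of the immediate basins of $\beta$.
\end{enumerate}
Then there are rational maps $f_m\to g$ of the same degree, and David homeomorphisms $\psi_m$ converging uniformly to the identity, with the following properties. The preimages under $\psi_m$ of the immediate basins of $\beta$ are immediate attracting basins of $f_m$. Outside them $\psi_m\circ f_m=g\circ\psi_m$, and $\psi_m(J(f_m))=J(g)$. The $f_m$ are Newton maps of polynomials in case (i), and polynomials in case (ii).
\end{theo}

In (ii) the Julia set need not be connected. We do not settle the conjecture for the polynomials excluded there, and we make no claim about the continuity of the bijection in Main Theorem~\ref{Thm:Main}.

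The proof of Main Theorem~\ref{Thm:Main} has three parts: existence of the surgery (Theorem~\ref{Thm:Exist}), injectivity (Theorem~\ref{Thm:Inj}) and surjectivity (Theorem~\ref{Thm:Surj}). The first and the third rest on one estimate, Proposition~\ref{Prop:Area}. It says that the set of points whose orbits come very close to $\beta$ has exponentially small area, however the critical orbits recur. The estimate involves only moduli of annuli. It can therefore be run along an iteration of Thurston type, before the perturbed map is known to exist.

Several ingredients come from earlier work. The local model is a version of those in \cite{Ha1,CT}, and the idea of controlling a plumbing by the distortion of maps that are conformal off many small discs is due to Cui and Tan. For Newton maps of polynomials, the bridges of Section~\ref{Sec:Bridges} are due to Drach, Lodge, Schleicher and Sowinski \cite{DLSS}, who also comment on the parabolic case, and to Wang, Yin and Zeng \cite{WYZ}. For polynomials they are close to results in \cite{GM,Ki}. We give one proof for all cases, based on a fixed point count in the manner of \cite{GM}. Degree bounds for first entries are standard in puzzle theory \cite{KSS}, and the passage from bounded degree to area follows the pattern of porosity arguments \cite{PR}. For general background see \cite{Mi}.

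\section{Dynamical properties of rational Newton maps}\label{Sec:Newton}

A rational map fixing $\infty$ is a Newton map $N_{pe^q}$ if and only if each finite fixed point has a multiplier $1-1/m$ with $m\in\mathbb N$ \cite{RS}. The multiplicity of the fixed point $\infty$ is then $\deg q+1$. All Fatou components are simply connected \cite{Sh}, so on an immediate basin the map is conformally conjugate to a Blaschke product. The \emph{invariant accesses} are the prime ends fixed by this product. In a basin of $\infty$, the \emph{dynamical access} is the one to which the orbits converge. For the Newton map of a polynomial with at least three distinct roots, the immediate basins of the roots have locally connected boundaries \cite[Theorem~1.1]{WYZ}, and hence so do their preimages.

Put $P_{k,a}(z)=(z^k+a)/(1+az^k)$. Minimal maps have the following \emph{normal form}. In suitable Riemann coordinates on the components of the marked basins, or of the basin of $\infty$, the map is a power $z^k$ on each strictly preperiodic component. On an immediate basin it is $z^k$ in the marked case and $P_{k,(k-1)/(k+1)}$ in the parabolic case, with the marked or dynamical access at $1$. See \cite[\S2]{Ma1}, where the proof uses only the basin in question.

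\begin{lemma}\label{Lem:QC}
Let $f$ be a marked Newton map of a polynomial and let $\lambda\in\{0,\frac12\}$. There are a marked Newton map $f'$ of a polynomial and a quasiconformal map $\chi$ of $\Chat$, with $\bar\partial\chi=0$ a.e.\ off $\cA$, that conjugates $f$ to $f'$ outside a compact subset of $\cA$ and respects the markings, such that:
\begin{enumerate}[(a)]
\item on each marked immediate basin $f'$ is conjugate to some $P_{k,a}$, $0\le a<\frac{k-1}{k+1}$, whose attracting fixed point has multiplier $\lambda$, with the marked access at $1$;
\item every other critical orbit in the marked basins first enters an immediate basin at its critical point.
\end{enumerate}
In particular, $f'$ is minimal if $\lambda=0$.
\end{lemma}

\begin{proof}
This is the usual surgery in attracting basins (\cite[\S4.2]{BF}, \cite[\S2]{DLSS}), which we recall. As $a$ increases from $0$ to $\frac{k-1}{k+1}$, the multiplier goes continuously from $0$ to $1$, so $a$ can be chosen. Two Blaschke products of degree $k$ with attracting fixed points in $\D$ are conjugate near the circle by a quasiconformal map of $\D$, which can match prescribed boundary fixed points. Use it to replace $f$ by a quasiconformal copy of $P_{k,a}$ on each marked immediate basin. Next treat the finitely many strictly preperiodic components that contain critical points, in order of increasing preperiod. In each, replace $f$ on a relatively compact disc by a quasiregular map with one critical point, placed as in (b). An orbit visits each of these components at most once. So the new map preserves a bounded Beltrami coefficient supported in $\cA$, and integrating it gives $\chi$ and $f'$.
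\end{proof}

\section{David maps and the plumbing model}\label{Sec:Tools}

An orientation preserving homeomorphism $\psi\in W^{1,1}(\Chat)$ is a \emph{David homeomorphism} if its dilatation $\cK_\psi$ satisfies
\begin{equation}\label{Eq:David}
\area\{\cK_\psi>x\}\le Ce^{-\alpha x}\qquad(x\ge1)
\end{equation}
for some $C,\alpha>0$, in the spherical area. We use the following known facts.

\begin{theo}\label{Thm:David}
\begin{enumerate}[(a)]
\item \cite{Da}, \cite[Chapter~20]{AIM}. A Beltrami coefficient whose dilatation satisfies \eqref{Eq:David} is that of a David homeomorphism $\psi$. On any open set, a $W^{1,1}_{\rm loc}$ solution of the same Beltrami equation with locally integrable Jacobian agrees a.e.\ with a holomorphic function of $\psi$.
\item \cite[Chapter~20]{AIM}, \cite{HK}, \cite[\S2]{LMMN}. A David homeomorphism and its inverse preserve null sets and are differentiable a.e.\ with positive Jacobian. The inverse lies in $W^{1,2}$. Composition on either side with a quasiconformal map of $\Chat$ gives a David homeomorphism.
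\item \cite{Tu}. Let $\psi_k=z+O(1/z)$ be David homeomorphisms that are conformal outside a fixed disc and satisfy \eqref{Eq:David} with fixed constants. Then a subsequence converges uniformly to a David homeomorphism.
\end{enumerate}
\end{theo}

\begin{lemma}\label{Lem:Comp}
If $\psi$ is a David homeomorphism and $u\in W^{1,2}_{\rm loc}$ is continuous, then $u\circ\psi\in W^{1,1}_{\rm loc}$ and the chain rule holds a.e.
\end{lemma}

\begin{proof}
We have $|D\psi|^2=\cK_\psi J_\psi$. So for smooth $u$ and compact $E$, the Cauchy--Schwarz inequality gives $\int_E|D(u\circ\psi)|\le\|Du\|_{L^2(\psi(E))}(\int_E\cK_\psi)^{1/2}$. Approximate $u$ by smooth functions.
\end{proof}

For $T\ge1$ put
\[
\|\zeta\|=\max(|\re\zeta|,|\im\zeta|),\qquad L_T=\{\re\zeta\le T,\ |\im\zeta|\le T\},\qquad \cC_T=\C/4Ti\mathbb Z\cup\{+\infty\}.
\]
The surface $\cC_T$ is a plane with coordinate $e^{-\pi w/2T}$. The translation $w\mapsto w+1$ fixes $+\infty$ with multiplier $e^{-\pi/2T}$. We regard $L_T$ as a subset of both $\C$ and $\cC_T$.

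\begin{lemma}[Plumbing model]\label{Lem:Model}
There is a locally quasiconformal homeomorphism $\Theta_T:\C\to\cC_T$ that is the identity on $L_T+1$, satisfies $\re\Theta_T(\zeta)=-\|\zeta\|$ for $\|\zeta\|\ge3T$, and maps $[3T,\infty)$ into the line $\im w=2T$. Its dilatation is at most $C(1+\|\zeta\|/T)$, with an absolute constant $C$.
\end{lemma}

\begin{proof}
Let $\Theta_1$ be the identity on $L_1+1$. For $r\ge3$ map the arc $\{\|\zeta\|=r\}\sm L_1$, proportionally to arclength, onto the segment from $-r+i$ to $-r+3i$. The dilatation there is $O(r)$. What remains on each side is a piecewise smooth Jordan domain without cusps, and the boundary correspondence is piecewise linear. It therefore extends quasiconformally. Put $\Theta_T(\zeta)=T\Theta_1(\zeta/T)$.
\end{proof}

\section{Frames and bridges}\label{Sec:Bridges}

Let $g$ be a rational map of degree $d\ge2$. We build invariant sets from three kinds of pieces.

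\emph{Petals.} At a parabolic cycle, the inverse Fatou coordinates extend along the sepals. Thus for large $T_0$ there are univalent maps $\tau_j$, one for each immediate basin, defined near $\overline{\C\sm L_{T_0}}$ and tending to the cycle as $\zeta\to\infty$. They satisfy $g(\tau_j(\zeta))=\tau_{j'}(\zeta+1)$ for a permutation $j\mapsto j'$. For $T\ge T_0$ put
\[
E_T=\bigcup_j\tau_j(\C\sm L_T).
\]
The closures of the components of $E_{T_0}$ are the \emph{petals}.

\emph{Channels.} Suppose that a cycle of disjoint analytic arcs in an immediate attracting basin lands on a repelling or parabolic cycle. Thicken the arcs, invariantly near the landing points, to narrow closed \emph{channels}. This amounts to lifting a thin annulus from the quotient torus or cylinder. For a cycle of simply connected basins, such arcs come from a boundary fixed point of the Blaschke product representing the return map. They land at fixed points of that return map.

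\emph{Cores.} A \emph{core} is a compact neighborhood of an attracting cycle in its immediate basin. It has analytic boundary, has one component at each point of the cycle, and is mapped into its interior. We take it large enough to contain the outer ends of the channels.

\begin{defin}[Frame]
A \emph{frame} is a connected finite union $\Delta$ of cores, channels and petals, which contains the cores of its channels and all petals of its parabolic cycles.
\end{defin}

The following properties are immediate from the construction and the flower theorem. They persist when $g$ is replaced by an iterate.
\begin{enumerate}[(F1)]
\item We have $g(\Delta)\subset\Delta$, and $Z=\Delta\cap J(g)$ is a finite set of periodic points. Each point of $\Delta\sm Z$ is eventually mapped into the interior of $\Delta$.
\item Near $Z$ the frame is invariant under the local inverse $h$ of $g$ that preserves $Z$. Its complement there consists of finitely many \emph{sectors}, each with a vertex and two sides. Near $Z$, the closed sectors and the channels lie in $\cP\cup Z$. Here $\cP$ is a union of repelling petals and punctured linearization domains, $h(\cP)\subset\cP$, and the iterates of $h$ converge uniformly to $Z$ on $\cP$. No orbit outside $Z$ converges to $Z$ within the closed sectors.
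\end{enumerate}
We treat sectors as germs. A \emph{bridge} is an arc that crosses a sector from side to side and lies in $g^{-K}(\Delta)$ for some $K$. Let $\Delta^j$ be the component of $g^{-j}(\Delta)$ containing $\Delta$. These continua increase and are locally connected. They all have the same sectors at $Z$.

\begin{lemma}\label{Lem:Rouche}
Let $V$ be a component of $\Chat\sm\Delta^j$ without fixed points, and let $V'\subset V$ be a component of $g^{-1}(V)$. Then the degree of $g:V'\to V$ is at most the number of invariant sectors in $V$.
\end{lemma}

\begin{proof}
Let $\delta$ be the degree and $\rho:V\to\D$ a Riemann map. Its inverse extends continuously to $\overline\D$. By Rouch\'e's theorem, $\rho\circ g-r\rho$ has $\delta$ zeros $z_r\in V'$ for $0<r<1$. If $\rho(z_r)\to u$ along a sequence $r\to1$, then also $\rho(g(z_r))\to u$. So $\rho^{-1}(u)$ is a fixed point, which by (F1) lies in $Z$, and $u$ is the prime end of an invariant sector.

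Near $u$ the map $G=\rho\circ g\circ\rho^{-1}$ extends by reflection, with $G(u)=u$ and $G'(u)>0$. If $G'(u)\le1$, then by symmetry some nonconstant orbit converges to $u$ within $\overline\D$, contrary to (F2). Thus $G'(u)>1$, and for $r$ near $1$ the function $G(w)-rw$ has only one zero near $u$.
\end{proof}

\begin{prop}\label{Prop:Bridge}
Let $a$ be an invariant sector, and suppose that the component of $\Chat\sm\Delta$ containing $a$ has no fixed point. Then $a$ has bridges arbitrarily close to its vertex.
\end{prop}

\begin{proof}
Use a coordinate in which $\infty$ is interior to $\Delta$. Let $V_j$ be the component of $\Chat\sm\Delta^j$ containing $a$. These discs decrease, so for $j\ge j_0\ge1$ they all contain the same sectors and the same poles. Let $a_1,\dots,a_\ell$ be the invariant sectors among these, in cyclic order. As prime ends they cut the positively oriented boundary of $V_j$ into $\ell$ paths.

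\emph{Step 1: a path of degree one.} The components of $g^{-1}(\Delta^j)$ other than $\Delta^{j+1}$ are at positive distance from it. So the component of $g^{-1}(V_j)$ containing $a$ lies in $V_{j+1}$ and contains a collar of $\partial V_{j+1}$. Hence $g$ induces a covering from the circle of prime ends of $V_{j+1}$ to that of $V_j$. It fixes each $a_i$, and its degree is at most $\ell$ by Lemma~\ref{Lem:Rouche}. The $i$-th path of $V_{j+1}$ is mapped to the $i$-th path of $V_j$ followed by $e^i_j\ge0$ full turns, and $\sum_ie^i_j\le\ell-1$. Fix $i$ with $e^i_{j_0}=0$. Write $e_j=e_j^i$, and let $\Gamma_j$ be the $i$-th path of $V_j$. It starts along a side $R$ of $a_i$ and ends along a side $R'$ of $a_{i+1}$.

\emph{Step 2: an inverse branch.} For $j_0\le j<k$, join $a_i$ to $a_{i+1}$ by a cross-cut of $V_k$; none is needed if $\ell=1$. Let $\Omega_{j,k}$ be the part of $V_j\sm\overline{V_k}$ on the same side of it as $\Gamma_j$. Off $\partial V_j\cup\partial V_k$, the winding number of the closed path $\Gamma_j-\Gamma_k$ is the indicator function of $\Omega_{j,k}$. These sets contain no poles. By the argument principle, a point $w\notin\partial V_j\cup\partial V_k$ has
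\[
\mathbf 1_{\Omega_{j,k}}(w)+e_j\mathbf 1_{V_j}(w)-e_k\mathbf 1_{V_k}(w)
\]
preimages in $\Omega_{j+1,k+1}$. Taking $w\in V_k$ gives $e_k\le e_j$, so all $e_j$ vanish. Then each point of $\Omega_{j,k}$ has exactly one preimage in $\Omega_{j+1,k+1}$. This defines a holomorphic branch $H:\Omega\to\Omega$ of $g^{-1}$ on $\Omega=\bigcup_k\Omega_{j_0,k}$.

\emph{Step 3: for fixed $j$ and large $k$, the path $\Gamma_k$ meets $\partial V_j$ only on $R$ and $R'$, arbitrarily near their vertices.} Call a prime end of $V_j$ \emph{lasting} if it lies in the closure of every $V_k$, taken in the prime end compactification of $V_j$. By compactness it suffices to show that no prime end interior to $\Gamma_j$ is lasting.

The point under a lasting prime end lies on $\partial V_k$ for all $k\ge j$. Since $g(\partial V_{k+1})=\partial V_k$, its orbit avoids the interior of $\Delta$. By (F1) it belongs to the finite set $g^{-j}(Z)$, near which all $g^{-k}(\Delta)$, $k\ge j$, coincide. So the lasting prime ends are finite in number, and they are prime ends of all $V_k$, $k\ge j$. As $g:\Gamma_{j+1}\to\Gamma_j$ preserves order, it induces an increasing injection of the finite set of lasting prime ends interior to $\Gamma_j$ into itself. This is the identity, so these prime ends are invariant sectors. But there is none between $a_i$ and $a_{i+1}$.

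\emph{Step 4: shrinking.} By Step 3, for large $j$ the path $\Gamma_j$ has a subpath $\Gamma$ from $R$ to $R'$, with endpoints close to the vertices and with interior in $V_{j_0}$. By Step 3 applied to $V_j$, this interior lies in $\Omega$. In the sectors near the two endpoints we have $H^m=h^m$, first close to the sides by uniqueness of the preimage and then by analytic continuation. There $h^m$ converges uniformly to the vertex. The family $H^m$ is normal, so the paths $H^m(\Gamma)$ shrink to a single vertex. They lie in $g^{-j-m}(\Delta)$, meet $\Delta$ only at their ends, start in $a_i$ and end in $a_{i+1}$. Hence $a_i=a_{i+1}$, so $\ell=1$, and the paths contain bridges of $a$.
\end{proof}

We call a frame \emph{adapted} to a cycle $\beta\subset Z$ if every sector at $\beta$ has arbitrarily small bridges and, in a coordinate in which $\infty$ is interior to $\Delta$, all poles of $g$ lie in some $\Delta^K$.

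\begin{cor}\label{Cor:Frame}
An adapted frame exists if $g$ is a rational Newton map and $\beta$ is its non-attracting fixed point. One also exists in case (ii) of Theorem~\ref{Thm:GM}.
\end{cor}

\begin{proof}
For a Newton map, take a core and an invariant channel for each root, and add the petals if $\beta$ is parabolic. The channels land at $\beta$, the only fixed point in $J(g)$. This frame contains all fixed points and all its sectors are invariant, so Proposition~\ref{Prop:Bridge} applies. Send an interior point of $\Delta$ to $\infty$. Choose $j$ so that every sector has a bridge in $\Delta^j$ cutting off a region without poles.

Suppose that a pole lies in a component $C\ne\Delta^{j+1}$ of $g^{-1}(\Delta^j)$, and let $V$ be the component of $\Chat\sm\Delta^j$ containing $C$. Since $g(C)=\Delta^j\supset\partial V$, some component of $g^{-1}(V)$ is adjacent to $C$, and it lies in $V$. By Lemma~\ref{Lem:Rouche}, $V$ contains a sector. So $V$ is cut off by a bridge and has no pole, a contradiction.

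Now let $g$ be a polynomial and $\nu$ the period of the immediate basins of $\beta$. Let $\Lambda$ be the union of the components of the filled Julia set that meet $\beta$; none of them is a point. Each fixed point of $g^\nu$ in $\Lambda$ is attracting, repelling or parabolic. Each repelling or parabolic one is the landing point of a smooth periodic external ray. This is Douady's theorem \cite[\S18]{Mi} if $J(g)$ is connected, and the theorem of \cite{PZ} otherwise. Take channels along these cycles of rays, and the petals of the parabolic points. For the attracting cycles take cores, and channels landing at fixed points of $g^\nu$. Finally take a core at $\infty$ so large that it separates $\Lambda$ from the other fixed points of $g^\nu$. The sectors at $\beta$ are invariant under $g^\nu$, and Proposition~\ref{Prop:Bridge} applies to $g^\nu$. The only pole is $\infty\in\Delta$.
\end{proof}

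\section{An area estimate}\label{Sec:Area}

In this section $\beta$ is a parabolic cycle or a repelling fixed point of $g$, and $\Delta$ is a frame adapted to it, with $\infty$ in its interior. Areas are Euclidean. Fix a bounded open neighborhood $\cN$ of $Z$ so small that $h\circ g=\id$ on $\cN$, that $\overline\cN$ misses $g^{-1}(\beta)\sm\beta$, and that $\overline{g(\cN\sm\Delta)}\subset\cP\cup Z$.

\subsection*{A nest of discs}
Join small bridges across the channels. This gives a set $\gamma\subset\cP$ contained in some $g^{-K}(\Delta)$. It is a Jordan curve around $\beta$ in the repelling case, and it consists of one arc between any two adjacent petals in the parabolic case. Let $P$ be the region that it cuts off. All but finitely many $h^k(P)$ lie in $P$. So after replacing $\gamma$ by the outer boundary of $\bigcup_{k\ge0} h^k(P)$ we may assume that $h(P)\subset P$. In the parabolic case, prolong the arcs along the boundaries of the petals to the points $\tau_j(-b\pm iT_0)$, where $b$ is a large constant.

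For integers $s\ge0$, let $D_s$ be the neighborhood of $\beta$ bounded by $h^s(\gamma)$ and, in the parabolic case, by the arcs $\tau_j(\{\|\zeta\|=s+b\}\sm L_{T_0})$. It consists of one Jordan disc at each point of $\beta$, and it shrinks to $\beta$ as $s\to\infty$. Let $D_s^*$ be the union of the components of $g^{-1}(D_s)$ that miss $\beta$. If $\gamma$ is small and $K$ is large, then $\Delta^K$ contains all poles and
\begin{gather}
\overline{D_0}\subset\cN,\qquad D_0^*\cap(\Delta\cup\cN)=\emptyset,\qquad D_{s+1}\subset D_s,\qquad\overline{D_{s+K}}\subset D_s,\label{Eq:N1}\\
\partial D_s\subset\Delta\cup h^s(\gamma)\subset g^{-s-K}(\Delta),\label{Eq:N2}\\
g(D_{s+1}\sm\Delta)=D_s\sm\Delta,\qquad g^{-1}(D_s)\subset D_s\cup D_s^*\cup\Delta.\label{Eq:N3}
\end{gather}

A \emph{copy of $D_s$ of order $m\ge1$} is a component of $g^{-(m-1)}(D_s^*)$. The copies of order $0$ are the components of $D_s$. Let $X_s^N$ be the union of the copies of order at most $N$, and put $X_s=\bigcup_NX_s^N$. Call a Jordan disc in $\C$ \emph{small} if it contains at most one critical value of $g^K$.

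\begin{lemma}\label{Lem:Copies}
Suppose that the components of $D_s$ are small, and let $W$ be a copy of $D_s$ of order $m\ge1$.
\begin{enumerate}[(a)]
\item $W$ misses $\Delta$. If $W$ meets $\partial D_t$, then $t<m\le t+K$.
\item $W$ is simply connected. So are all iterated preimage components of a small disc that misses $\Delta$.
\item If at most $L$ of the sets $W,g(W),\dots,g^{m-1}(W)$ meet $D_s$, then $g^m|_W$ has degree at most $d^{(L+1)(2d-2)}$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) The frame is forward invariant and misses $D_0^*$. A point $y\in W\cap\partial D_t$ therefore lies on $h^t(\gamma)$. Then $g^j(y)\in\overline{D_0}$ for $j\le t$ and $g^j(y)\in\Delta$ for $j\ge t+K$, whereas $g^{m-1}(y)\in D_0^*$.

(b) For orders up to $K$ this follows from smallness. A preimage component $W$ of higher order misses $g^{-K}(\Delta)$. Since $\Delta^K$ joins all poles to $\infty$, a Jordan curve in $W$ encloses no pole. By induction $g(W)$ is simply connected, so by the maximum principle the enclosed region lies in $W$.

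(c) Let $j<m$ be the last index for which $g^j(W)$ contains a given critical point $c$. If $c\in g^i(W)$ with $i<j$, then $g^{i+m-j}(W)$ meets $D_s$ at $g^{m-j}(c)$. So $c$ lies in at most $L+1$ of the sets. By (b), $g$ is univalent on those that contain no critical point.
\end{proof}

\subsection*{Test annuli}
By the classification of Fatou components, the orbit of a compact subset of the Fatou set stays away from the non-periodic points $g^{-1}(\beta)\sm\beta$. So we can fix $r$ such that the orbit of a neighborhood of $\Delta\sm\cN$ avoids $D_r^*$. Let $Y$ be the closure of the set of points outside $\cN$ whose orbits meet $D_r^*$. It is compact and misses $\Delta\cup\overline{D_0}$.

Since the Fatou set is dense, we can cover $Y$ by finitely many round discs $B_i'$ that lie in slightly larger concentric discs $B_i$ with the following properties. The disc $B_i$ is small and misses $\Delta\cup D_0$. It lies in $\cP$ if it meets $g(\cN\sm\Delta)$. Some closed angular portion $S_i$ of the annulus $A_i=B_i\sm\overline{B_i'}$ lies in the Fatou set. We call $(A_i,S_i)$ the \emph{test pairs}. Fix $s_0\ge r$ such that the components of $D_{s_0}$ are small and the orbits of all $S_i$ avoid $D_{s_0}^*$.

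Let $A$ be an annulus, $S$ a Borel set and $\phi$ a homeomorphism of the plane. We say that $(A,S)$ is \emph{$c$-good} for $\phi$ if two quantities are at least $c$: the modulus of $\phi(A)$, and the modulus of the family of curves in $\phi(A\cap S)$ that join the two boundary components of $\phi(A)$.

\begin{lemma}\label{Lem:Density}
Let $R:V\to B$ be a proper holomorphic map of degree at most $\delta$ between bounded simply connected domains. Let $B'\Subset B$ be a Jordan disc such that $(B\sm\overline{B'},S)$ is $c$-good for the identity. If $R(x)\in B'$, then for some $r>0$
\[
\area\bigl(\D(x,r)\cap R^{-1}(S\sm \overline{B'})\bigr)\ge c'r^2,\qquad c'=c'(c,\delta)>0 .
\]
\end{lemma}

\begin{proof}
Let $V'$ be the component of $R^{-1}(\overline{B'})$ containing $x$, and let $r$ be twice its diameter. Pulling back the capacitary potential shows that $V\sm V'$ has modulus at least $c/\delta$. By Teichm\"uller's estimate, the distance from $V'$ to $\partial V$ is at least $c_1r$, where $c_1=c_1(c,\delta)\le\frac12$. Lift the crossing curves in $S$, starting from $V'$. A holomorphic map does not increase the modulus of a curve family, so the lifts form a family of modulus at least $c$. Each lift has length at least $c_1r$ within $\D(x,r)$. Hence the area in question is at least $c\,c_1^2r^2$.
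\end{proof}

\begin{prop}[Area estimate]\label{Prop:Area}
Let $\phi_0,\dots,\phi_N$ be homeomorphisms of $\Chat$ fixing $\infty$, such that $\phi_{j-1}\circ g\circ\phi_j^{-1}$ is holomorphic off $\phi_j(\Delta)$. Let $s\ge s_0$ and $t\ge s+K$. Assume that
\begin{enumerate}[(i)]
\item the test pairs are $c$-good for $\phi_j$, $j<N$;
\item for each component $A$ of $D_s\sm\overline{D_t}$, the pair $(A,\Delta)$ is $c$-good for $\phi_j$, $j\le N$.
\end{enumerate}
Then $\area\phi_N(X^N_{t+K})\le\theta\area\phi_N(X^N_s)$, where $\theta<1$ depends on $c$ and on the data fixed above, but not on $s$, $t$ or $N$.
\end{prop}

\begin{proof}
Put $G=X_s^N\sm X_{t+K}^N$. We show that each $x\in X_t^N$ has a disc $\D(\phi_N(x),r)$ in which $\phi_N(G)$ has area at least $c'r^2$. Vitali's covering lemma then gives $\area\phi_N(X_{t+K}^N)\le C\area\phi_N(G)$, which is the assertion with $\theta=C/(C+1)$.

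Write $x_j=g^j(x)$. Let $m$ and $m'$ be the least orders of copies of $D_s$ and of $D_t$ containing $x$, so that $m\le m'\le N$. For $j<m'$ we have $x_j\notin\Delta$. Hence \eqref{Eq:N3} and the minimality of $m,m'$ give
\begin{equation}\label{Eq:First}
x_j\notin D_s\quad(j<m),\qquad x_j\notin D_t\quad(j<m').
\end{equation}

\emph{Case 1: $m'\le m+s+K$.} Let $W$ be the copy of $D_s$ of order $m'$ containing $x$. Suppose that $g^j(W)$ meets $D_s$, where $j<m'$. One possibility is that it meets $\partial D_s$, which by Lemma~\ref{Lem:Copies}(a) happens for at most $K$ indices. Otherwise $x_j\in D_s$, so $j\ge m$. Then $x_j,\dots,x_{j+s}\in D_0$ while $x_{m'-1}\in D_0^*$, so $j<m'-s\le m+K$. Altogether there are at most $2K$ such indices, and Lemma~\ref{Lem:Copies}(c) bounds the degree of $g^{m'}|_W$.

Apply Lemma~\ref{Lem:Density} to the holomorphic map $\phi_{N-m'}\circ g^{m'}\circ\phi_N^{-1}$ on $\phi_N(W)$, using (ii). It remains to check that a point $z\in W$ with $g^{m'}(z)\in\Delta\sm\overline{D_t}$ lies in $G$. Certainly $z\in X_s^N$. Suppose that $z$ lies in a copy of $D_{t+K}$ of order $j$. The position of $g^{m'}(z)$ excludes $j\ge m'$. If $j<m'$, then by \eqref{Eq:First} the copy $g^j(W)$ meets both $\partial D_t$ and $\partial D_{t+K}$. This contradicts Lemma~\ref{Lem:Copies}(a).

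\emph{Case 2: $m'>m+s+K$.} Let $k$ be the first index $k\ge m+s+K$ with $x_k\notin\cN$. Since $x_{m'-1}\in D_t^*$, we have $k<m'$ and $x_k\in Y$. Choose $i$ with $x_k\in B_i'$, and let $V$ be the component of $g^{-k}(B_i)$ containing $x$. As $B_i$ misses $\Delta$, the set $g^j(V)$ misses $g^{-(k-j)}(\Delta)$. So by \eqref{Eq:N2},
\begin{equation}\label{Eq:Miss}
g^j(V)\cap\partial D_u=\emptyset\qquad\text{whenever } u+K\le k-j .
\end{equation}
In particular $g^m(V)\subset D_s$, and $V$ lies in the copy $W$ of $D_s$ of order $m$ containing $x$.

We bound the degree of $g^k|_V$. By \eqref{Eq:First} and Lemma~\ref{Lem:Copies}(a), at most $K$ of the sets $g^j(W)$, $j<m$, meet $D_s$. So the first $m$ steps have bounded degree. The next $s$ steps take place in $D_0$ and are univalent. The following $K$ steps have degree at most $d^K$. If any steps remain, then $B_i\subset\cP$ and they are inverted by $h$.

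Apply Lemma~\ref{Lem:Density} to $\phi_{N-k}\circ g^k\circ\phi_N^{-1}$ on $\phi_N(V)$, using (i). It remains to check that a point $z\in V$ with $g^k(z)\in S_i$ lies in $G$. We have $z\in W\subset X_s^N$. Suppose that $z$ lies in a copy of $D_{t+K}$ of order $j$. The choice of $s_0$ excludes $j>k$. If $k-j\ge t+K$, then $g^j(V)$ misses $\partial D_t$ by \eqref{Eq:Miss} and contains $x_j\notin D_t$, so it misses $D_{t+K}$. If $0\le k-j<t+K$, then \eqref{Eq:N3} gives $g^k(z)\in D_0$, although $B_i$ misses $D_0$. So no $j$ is possible.
\end{proof}

\begin{cor}\label{Cor:Area}
If $\beta$ is the repelling fixed point of the Newton map of a polynomial, then the set of points whose orbits meet $D_s$ has area at most $Ce^{-\alpha s}$, for some $C,\alpha>0$.
\end{cor}

\begin{proof}
Here $h(D_s)=D_{s+1}$, so the set is $X_s$. Take $\phi_j=\id$ and $t=s+K$. The annuli $D_s\sm\overline{D_{s+K}}$ are crossed by a channel and are equivalent to each other under $h$. So (ii) holds with a fixed $c$. Let $N\to\infty$ and iterate.
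\end{proof}

\section{Existence of parabolic surgery}

\begin{theo}[Existence of parabolic surgery]\label{Thm:Exist}
Every $n$-marked Newton map $f$ of a polynomial admits a surgery map to a minimal Newton map $N_{pe^q}$ of the same degree, with $\deg q=n$.
\end{theo}

\begin{proof}
By Lemma~\ref{Lem:QC} and Theorem~\ref{Thm:David}(b), we may assume that $f$ has properties (a) and (b) of that lemma with $\lambda=\frac12$. Let $\beta$ be the repelling fixed point and $U_1,\dots,U_n$ the marked immediate basins.

The Koenigs function $\kappa$ of $P_{k,a}$ at its fixed point $\xi\in(0,1)$, normalized by $\kappa'(\xi)=1$, has the singular values $2^m\kappa(0)<0$, $m\ge0$. So $\kappa^{-1}$ extends univalently to $\C\sm(-\infty,\kappa(0)]$, and it maps the positive axis onto $(\xi,1)$. Put $T=\pi/(2\log2)$ and substitute $\kappa(0)2^{-w}$ for the variable. We obtain univalent maps
\[
\sigma_j:\cC_T\sm(-\infty,0]\to U_j,\qquad f(\sigma_j(w))=\sigma_j(w+1),
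\]
which send the line $\im w=2T$ into the marked access. The sets $\sigma_j(\{-r-1\le\re w\le-r\}\sm L_T)$ have bounded hyperbolic diameter in $U_j$. They therefore tend to $\beta$ as $r\to\infty$, and near $\beta$ they are successive images under $h$. Hence
\begin{equation}\label{Eq:Deep}
\sigma_j(w)\in D_s\qquad\text{if } w\notin L_T,\ \re w\le-s-C .
\end{equation}

Put $\iota_j=\sigma_j\circ\Theta_T$ on $\C\sm L_T$, and let $\Sigma$ be the union of the images of the $\iota_j$. Define $G(\iota_j(\zeta))=\iota_j(\zeta+1)$ on $\Sigma$, and $G=f$ elsewhere. Since $\Theta_T$ is the identity on $L_T+1$, the map $G$ is $f$ precomposed with a homeomorphism supported in $\overline\Sigma$. So it is a branched covering with the same critical points. On $\Sigma$ let $\mu$ be the Beltrami coefficient of the $\iota_j^{-1}$. Pull it back to $\cA$ by the first entry map to $\Sigma$, and put $\mu=0$ off $\cA$. Then $\mu$ is $G$-invariant, and its dilatation is locally bounded in $\cA$.

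By Lemma~\ref{Lem:Model} and \eqref{Eq:Deep}, the dilatation of $\mu$ is $O(s)$ at points whose orbits avoid $D_s$. So Corollary~\ref{Cor:Area} gives \eqref{Eq:David}. Let $\psi$ integrate $\mu$, normalized by $\psi(\beta)=\infty$, and put $g=\psi\circ G\circ\psi^{-1}$. On $\psi(\cA)$ this map is holomorphic because $\psi$ and $G$ are locally quasiregular on $\cA$. Off $\psi(\overline\Sigma)$ it is holomorphic by Theorem~\ref{Thm:David}(a), applied to $\psi\circ f$. The remaining point $\infty$ is removable, so $g$ is rational of degree $d$.

The finite fixed points of $g$ are the images of the $d-n$ unmarked roots, near which $\psi$ is conformal. So $\infty$ has multiplicity $n+1$, and $g=N_{pe^q}$ with $\deg q=n$. Both Julia sets are closures of the backward orbit of the non-attracting fixed point, so $\psi(J(f))=J(g)$. All $G$-orbits in $\cA$ converge to $\beta$, and the orbits $\iota_j(3T+m)$ do so in the marked accesses. Hence the $\psi(U_j)$ are the $n$ immediate basins of $\infty$, and marked accesses become dynamical ones. Near every other prime end $G=f$. Thus $\psi$ is a surgery map. Finally, $g$ is minimal because $G=f$ outside the $U_j$ and $G$ has one critical point in each $U_j$.
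\end{proof}

\section{Injectivity of parabolic surgery}

\begin{theo}[Injectivity of parabolic surgery]\label{Thm:Inj}
For $i=1,2$ let $\psi_i$ be a surgery map from $f_i$ to $g_i$, where the maps have degree $d\ge3$.
\begin{enumerate}[(a)]
\item If $f_1=f_2$ as marked maps and $g_1,g_2$ are minimal, then $g_1$ and $g_2$ are affinely conjugate.
\item If $g_1=g_2$ and $f_1,f_2$ are minimal, then $f_1$ and $f_2$ are conjugate by an affine map that respects the markings.
\end{enumerate}
\end{theo}

\begin{proof}
In case (a) put $\chi=\psi_2\circ\psi_1^{-1}$ and $\sigma=\psi_1$. In case (b) put $\chi=\psi_2^{-1}\circ\psi_1$ and $\sigma=\id$. In both cases $\chi$ maps the dynamical plane of one minimal map to that of the other, and $u=\chi\circ\sigma$ lies in $W^{1,1}$. In case (b) this follows from Theorem~\ref{Thm:David}(b) and Lemma~\ref{Lem:Comp}. Moreover $\bar\partial u=\bar\partial\sigma=0$ a.e.\ outside the marked basins $\cA$ of $f_1$.

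Let $W$ run through the components of $\sigma(\cA)$. Their boundaries are locally connected, being homeomorphic to boundaries of root basins. In the normal form coordinates, $\chi$ induces orientation preserving circle homeomorphisms that conjugate the normal forms. For an immediate basin, this homeomorphism fixes $1$ and commutes with the Blaschke product. It therefore fixes the dense set of iterated preimages of $1$, and it is the identity. For the other components it is a rotation, by induction on the preperiod. So there are conformal maps $\chi_W:W\to\chi(W)$ that extend continuously to $\overline W$, agree with $\chi$ on $\partial W$, and conjugate the dynamics. Let $\chi'$ be the bijection equal to $\chi_W$ on each $W$ and to $\chi$ elsewhere. Put $u'=\chi'\circ\sigma$.

We claim that $u'\in W^{1,1}$. Choose the coordinate in the target so that $\infty$ is interior to one of the sets $\chi(W)$. Away from a compact subset of that component, all our maps are then uniformly bounded. On $U=\sigma^{-1}(W)$ we have
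\[
\int_U|Du'|\le\Bigl(\int_U\cK_\sigma\Bigr)^{1/2}\bigl(\area\chi(W)\bigr)^{1/2},
\]
and the right side is summable over $W$ by the Cauchy--Schwarz inequality. The function $u'-u$ is continuous on $\overline U$ and vanishes on $\partial U$. So its extension by zero lies in $W^{1,1}$, with zero derivative a.e.\ off $U$. The sum of these extensions converges in $W^{1,1}$. This proves the claim, and it shows that $Du'=Du$ a.e.\ off $\cA$.

Thus $u'$ solves the Beltrami equation of $\sigma$. Its Jacobian is integrable, since the images of the pieces are disjoint. By Theorem~\ref{Thm:David}(a), $\chi'$ agrees a.e.\ with a rational map, which has degree one because $\chi'$ is injective. This M\"obius map equals $\chi_W$ on each $W$, so it conjugates the two Newton maps by the identity theorem. It preserves the non-attracting fixed point and the distinguished accesses.
\end{proof}

\section{Surjectivity of parabolic surgery}

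We prove the converse surgery for any parabolic cycle with an adapted frame.

\begin{theo}[Plumbing without geometric finiteness]\label{Thm:Surj}
Let $g$ be a rational map with a parabolic cycle $\beta$ and a frame adapted to it. For all large $T$ there are a rational map $f_T$ of the same degree and a David homeomorphism $\psi_T$ such that:
\begin{enumerate}[(a)]
\item $\psi_T\circ f_T=g\circ\psi_T$ outside $\psi_T^{-1}(E_T)$, and $\psi_T(J(f_T))=J(g)$;
\item $\bar\partial\psi_T=0$ a.e.\ outside the preimage of the basin of $\beta$;
\item $\psi_T^{-1}(\beta)$ is a repelling cycle, and an immediate basin of $\beta$ of period $\nu$ is the image of an immediate attracting basin with multiplier $e^{-\nu\pi/2T}$;
\item $\psi_T\to\id$ and $f_T\to g$ uniformly as $T\to\infty$.
\end{enumerate}
\end{theo}

\begin{proof}
\emph{Idea of proof.} In Part A we modify $g$ on $E_T$ and pull back a conformal structure repeatedly, which gives uniformizing maps $\phi_N$. In Part B we show that if the earlier maps are close to the identity, then the hypotheses of the area estimate hold. In Part C the area estimate makes the maps $\phi_N^{-1}$ uniformly David, and this in turn keeps $\phi_N$ close to the identity. In Part D we pass to the limit.

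We keep the notation of Section~\ref{Sec:Area}. Constants do not depend on $T$ or $N$.

\subsection*{Part A: the model and its pullbacks}
On $E_T$ let $F$ be the translation by $1$ in the coordinates $\Theta_T\circ\tau_j^{-1}$, that is,
\[
F\bigl(\tau_j(\Theta_T^{-1}(w))\bigr)=\tau_{j'}\bigl(\Theta_T^{-1}(w+1)\bigr),\qquad w\in\cC_T\sm L_T .
\]
Put $F=g$ elsewhere. As $\Theta_T$ is the identity on $L_T+1$, the map $F$ is $g$ precomposed with a homeomorphism supported in $\overline{E_T}$. So it is a branched covering of degree $d$, and $F(E_T)\subset E_T\subset\Delta$.

Let $\mu_0$ be the Beltrami coefficient of the maps $\Theta_T\circ\tau_j^{-1}$ on $E_T$, and $0$ elsewhere. Put $\mu_N=(F^N)^*\mu_0$ and $E_T^*=g^{-1}(E_T)\cap D_0^*$. The coefficient $\mu_0$ is $F$-invariant on $E_T$, and it vanishes on the sets $\tau_j((L_T+1)\sm L_T)$. Hence $\mu_1=\mu_0$ off $E_T^*$. By induction,
\begin{equation}\label{Eq:mu}
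\mu_N=\mu_0\ \text{ on }E_T,\qquad \mu_N=(g^m)^*\mu_0\ \text{ on }g^{-(m-1)}(E_T^*)\quad(1\le m\le N),
\end{equation}
and $\mu_N=0$ elsewhere. These sets are pairwise disjoint. So $\mu_N$ converges pointwise to a coefficient $\mu_\infty$ supported on $\cE_T=E_T\cup\bigcup_{m\ge0}g^{-m}(E_T^*)$. The sets $\cE_T$ are bounded and decrease with $T$. Their intersection is empty, because an orbit in the basin stays away from $g^{-1}(\beta)\sm\beta$. Thus $\area\cE_T\to0$.

The dilatation of $\mu_0$ is locally bounded off $\beta$. The case $N=0$ of Part B, which uses no uniformizing map, shows that the points of $\beta$ are punctures for this structure. So $\mu_0$ is integrated by a homeomorphism $\phi_0$ of $\Chat$. Pulling back by $F$ gives homeomorphisms $\phi_N$ for which $\phi_{N-1}\circ F\circ\phi_N^{-1}$ is rational. Each $\phi_N$ is locally quasiconformal off a finite set, with coefficient $\mu_N$. We normalize by $\phi_N(z)=z+O(1/z)$.

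Fix a disc $\D(0,R)$ containing $D_0$ and $\Chat\sm\Delta$. All $\phi_N$ are conformal outside it, so by Koebe's theorem they map it into $\D(0,2R)$. For $j<0$ put $\phi_j=\id$.

\subsection*{Part B: moduli of annuli}
Let $Q$ be the union of $\gamma$ and the segments $\tau_j([-b-1,-b+1]\pm iT_0)$. Let $Q'$ be its closed $3\eta$-neighborhood. Fix $\eta>0$ so small that $Q'\subset\cP$, and that every test pair is $c$-good, with a fixed $c$, for any homeomorphism that is $\eta$-close to the identity and conformal inside $S_i$. For large $T$ the set $Q'$ misses $E_T$, and all $\mu_N$ vanish on the $S_i$. We make the following hypothesis, which is empty for $N=0$:
\begin{equation}\label{Eq:Ind}
\sup|\phi_j-\id|\le\eta\qquad\text{for all } j<N .
\end{equation}
It gives (i) of Proposition~\ref{Prop:Area}. We now derive (ii).

Let $I_u$ be the union of the bands $\tau_j(\{\,|\|\zeta\|-u-b|\le1\}\sm L_{T_0})$. There is a constant $M$ such that $h^u(Q')\cup I_u\subset D_{u-M}\sm\overline{D_{u+M}}$ for all $u\ge M$. We claim that for $j\le N$, in the structure $\mu_j$,
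\begin{equation}\label{Eq:Ring}
\text{each component of } D_{u-M}\sm\overline{D_{u+M}}\text{ has modulus at least } c/\min(u,T).
\end{equation}
We use the maximum of two $\mu_j$-conformal metrics.

The first lives on $h^u(Q')$. All the sets $h^i(Q')$ miss $E_T$, so $\phi_{j-u}\circ g^u$ is $\mu_j$-conformal on $h^u(Q')$. Pull back the Euclidean metric by this map. By \eqref{Eq:Ind} its area is bounded, and a curve that starts on $h^u(Q)$ and leaves $h^u(Q')$ has length at least $\eta$.

The second lives on $I_u$, where $\mu_j=\mu_0$. It is the norm of the gradient of the function $\|\zeta\|$, so its area is the Dirichlet energy of that function. If $u+b\le4T$, the dilatation is bounded on $I_u$ and the energy is $O(u)$. Otherwise $\|\zeta\|=-\re\Theta_T(\zeta)$ on $I_u$, and the energy is $O(T)$.

A curve crossing the annulus meets $\partial D_u\subset h^u(Q)\cup I_u$. If it meets $h^u(Q)$, it has length at least $\eta$. If not, it cannot leave $I_u$ through the boundary of a petal. So $\|\zeta\|$ changes by at least $1$ along it within $I_u$, and it has length at least $1$, apart from a family of curves of modulus zero. This proves \eqref{Eq:Ring}.

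Fix an integer $s_1\ge\max(s_0,K,4M,2T_0)$ and let $T\ge s_1$. For $s\ge s_1$ put $t=s+\min(s,\lfloor T\rfloor)$. A component $A$ of $D_s\sm\overline{D_t}$ contains $\lfloor(t-s)/2M\rfloor$ disjoint nested annuli as in \eqref{Eq:Ring}, with $u\le2s$. By Gr\"otzsch's inequality its modulus is bounded below. It is also crossed by the curves
\[
\tau_i([-t-b,-s-b]+y\sqrt{-1}),\qquad T_0<y<\min(s,T),
\]
where $\tau_i$ is a petal at the point of $\beta$ that $A$ surrounds. These curves lie in $\Delta\sm E_T$, where $\mu_j=0$, and they form a family of modulus at least $\frac12$. So (ii) holds with a fixed $c$. For $N=0$, letting $s\to\infty$ also shows that the points of $\beta$ are punctures.

\subsection*{Part C: uniform David bounds}
Assume \eqref{Eq:Ind}. Apply Proposition~\ref{Prop:Area} repeatedly, along the levels
\[
t_0=s_1,\qquad t_{i+1}=t_i+\min(t_i,\lfloor T\rfloor)+K\le t_i+2T .
\]
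We get $\area\phi_N(X^N_{t_i})\le4\pi R^2\theta^i$. By \eqref{Eq:mu} and Lemma~\ref{Lem:Model}, the dilatation of $\mu_N$ outside $X_s^N$ is at most $C(1+s/T)$. So outside $X^N_{t_i}$ it is at most $C'(1+i)$. Hence $\phi_N^{-1}$ satisfies \eqref{Eq:David}, with constants independent of $T$ and $N$. Finite sets are removable for the Sobolev classes, so $\phi_N^{-1}$ is a David homeomorphism and
\begin{equation}\label{Eq:L2}
\int_{\D(0,R)}|D\phi_N|^2=\int_{\phi_N(\D(0,R))}\cK_{\phi_N^{-1}}\le C .
\end{equation}

Now take any sequence $T\to\infty$, with indices $N=N(T)$ for which \eqref{Eq:Ind} holds. By Theorem~\ref{Thm:David}(c), along a subsequence the $\phi_N$ converge uniformly to a homeomorphism. By \eqref{Eq:L2},
\[
\|\bar\partial\phi_N\|_{L^1}\le C(\area\cE_T)^{1/2}\to0 .
\]
So the limit is conformal by Weyl's lemma, and the normalization makes it the identity. Thus $\phi_{N(T)}\to\id$ uniformly.

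Apply this with $N(T)$ the least index for which $\sup|\phi_N-\id|>\eta$. It shows that no such index exists when $T$ is large. Then \eqref{Eq:Ind} holds for all $N$, and the same argument gives
\begin{equation}\label{Eq:Close}
\sup_N\,\sup|\phi_N-\id|\to0\qquad(T\to\infty).
\end{equation}

\subsection*{Part D: construction of the rational map}
Fix a large $T$. By Theorem~\ref{Thm:David}(c) there is a sequence $N_k\to\infty$ with $\phi_{N_k}\to\phi$ and $\phi_{N_k+1}\to\phi'$ uniformly, where $\phi^{-1}$ and $\phi'^{-1}$ are David homeomorphisms. By \eqref{Eq:L2} the derivatives converge weakly in $L^2_{\rm loc}$. Since $\mu_N\to\mu_\infty$ boundedly and pointwise, both $\phi$ and $\phi'$ solve the Beltrami equation of $\mu_\infty$. By Lemma~\ref{Lem:Comp}, $\phi'\circ\phi^{-1}\in W^{1,1}_{\rm loc}$, and by the chain rule its $\bar\partial$-derivative vanishes a.e. So it is conformal, and $\phi'=\phi$ by the normalization. Therefore
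\[
f_T=\phi\circ F\circ\phi^{-1}=\lim_k\phi_{N_k}\circ F\circ\phi_{N_k+1}^{-1}
\]
is a rational map of degree $d$. Put $\psi_T=\phi^{-1}$. Since $\mu_\infty=0$ off the basin, (b) holds. Since $F\to g$ uniformly as $T\to\infty$, (d) follows from \eqref{Eq:Close}.

Near $\beta$, the map $F$ decreases $\|\zeta\|$ by $1$ in the petals and equals $g$ outside them. So every orbit other than $\beta$ leaves a fixed neighborhood of $\beta$, and the cycle $\phi(\beta)$ is repelling \cite[\S8]{Mi}. The backward orbits of $\beta$ under $F$ and under $g$ coincide, and taking closures gives $J(f_T)=\phi(J(g))$. This proves (a). In particular $\phi$ maps Fatou components to Fatou components. Finally, the maps $\Theta_T\circ\tau_j^{-1}\circ\psi_T$ are conformal on $\phi(E_T)$, and they conjugate $f_T$ to $w\mapsto w+1$ on $\cC_T\sm L_T$. This proves (c).
\end{proof}

\section{Proof of Main Theorem~\ref{Thm:Main}}

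\begin{proof}[Proof of Theorem~\ref{Thm:GM}]
By Corollary~\ref{Cor:Frame}, Theorem~\ref{Thm:Surj} applies in both cases. Choose $T=T(m)$ with $e^{-\pi/2T}=1-1/m$, where $m$ is large.

In case (ii), $\infty$ is completely invariant under $f_T$, so $f_T$ is a polynomial. In case (i), $f_T$ has one repelling fixed point and $n$ new fixed points of multiplier $1-1/m$. Its other fixed points correspond to the roots of $p$. They keep their multipliers, because $\psi_T$ is conformal near them. Return to the original coordinate, and conjugate by a M\"obius map close to the identity so as to put the repelling point at $\infty$. Then $f_T$ is the Newton map of a polynomial, by the criterion in Section~\ref{Sec:Newton}.
\end{proof}

\begin{proof}[Proof of Main Theorem~\ref{Thm:Main}]
Part (a) follows from Theorems~\ref{Thm:Exist} and~\ref{Thm:Inj}(a).

For (b), let $g=N_{pe^q}$, and take $f=f_T$ and $\psi=\psi_T$ from the preceding proof. The curves $\tau_j([3T,\infty))$ lie in the dynamical accesses of $g$. By Lemma~\ref{Lem:Model} they are backward invariant under $F$. So their preimages under $\psi$ define invariant accesses in the $n$ new immediate basins of $f$, and we mark these. A petal reaches the boundary of its immediate basin only at the dynamical access, so $F=g$ near every other prime end. Hence $\psi$ is a surgery map from $f$ to $g$. Lemma~\ref{Lem:QC} with $\lambda=0$ gives a minimal marked map $f'$, and $\psi\circ\chi^{-1}$ is a surgery map from $f'$ to $g$. Uniqueness is Theorem~\ref{Thm:Inj}(b).

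Restricted to minimal maps, (a) and (b) define mutually inverse maps between the two sets of affine classes. Surgery maps are homeomorphisms of the sphere that conjugate the dynamics on the Julia sets, which gives the last assertion.
\end{proof}

A surgery map preserves the finiteness of critical orbits outside the marked basins, and the homeomorphisms constructed in \cite{Ma1} are surgery maps. So our bijection restricts to the one of \cite{Ma2} on postcritically finite maps.

\end{document}
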